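\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\CP{\mathcal{P}}
\newcommand\CJ{\mathcal{J}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{question}[subsection]{Question}
\newtheorem{condition}{Condition}

\begin{document}

\title[Nodal domains of non-Gaussian random waves]{Universality of the number of nodal domains of random waves on smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Nazarov--Sodin law for the number of nodal domains of random band-limited functions on every closed smooth Riemannian manifold, for arbitrary iid coefficients of mean zero and variance one, as soon as the spectral window has polynomial width. For random spherical harmonics in any dimension, the count is exponentially concentrated whenever the coefficients are subgaussian, and this assumption cannot be weakened.
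\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\ge 2$, and let $dx$ be its volume measure divided by $\Vol(M)$. Fix any real orthonormal basis $(\phi_j)$ of $L^2(dx)$ with
$$-\Delta\phi_j=\la_j^2\phi_j,\qquad \la_j\ge0.$$
The \emph{nodal domains} of a function $h$ on $M$ are the connected components of $\{h\ne0\}$. We write $N(h)$ for their number, which may be infinite. We will count the nodal domains of sums of eigenfunctions taken from a spectral window
$$J=\{j:\la-\eta\le\la_j\le\la\},\qquad n=|J|.$$

\begin{condition}[Assumption on the window]\label{cond:window}
The width $\eta=\eta(\la)\le\la$ tends to infinity, and $\eta/\la\to1-\alpha$ for some $\alpha\in[0,1]$.
\end{condition}

By Weyl's law, $n\asymp\eta\la^{d-1}$. The case $\alpha=1$ is called \emph{monochromatic}.

\subsection{Deterministic results}
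Courant's theorem gives $N(\phi_j)=O(\la_j^d)$ for large $j$. There is no matching lower bound, since spherical harmonics of large degree can have just two or three nodal domains \cite{Le}. For sums of eigenfunctions the upper bound fails as well.

\begin{theorem}\cite{BLS}\label{thm:BLS}
There is a smooth metric on the two dimensional torus for which some finite linear combinations of eigenfunctions have infinitely many nodal domains.
\end{theorem}

A bound of Courant type survives if one discards the domains on which the function stays small \cite{BP}. Here we count all of them.

\subsection{The random wave model}
Let $\xi_j$ be iid copies of a real random variable $\xi$ with mean zero and variance one, and set
\begin{equation}\label{eqn:f}
f=\frac1{\sqrt n}\sum_{j\in J}\xi_j\phi_j.
\end{equation}
We also consider the \emph{spherical model}. It is given by the same formula, where $M=S^d$, the $\phi_j$ $(j\in J)$ form any orthonormal basis of the spherical harmonics of degree $\ell$, and $\la^2=\ell(\ell+d-1)$. In that model $n\asymp\la^{d-1}$ and we put $\alpha=1$.

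Let $\rho_\alpha$ be the uniform probability measure on $\{\zeta\in\R^d:\alpha\le|\zeta|\le1\}$, which is a sphere when $\alpha=1$. Let $F$ be the centered stationary Gaussian field with spectral measure $\rho_\alpha$. The \emph{Nazarov--Sodin constant} $\nu=\nu_{d,\alpha}$ is the mean number of bounded nodal domains of $F$ per unit volume, each domain being placed at its barycenter. Counting only the domains of a given diffeomorphism type $H$ defines constants $\nu_H$. Only countably many types occur, and $\sum_H\nu_H=\nu$.

\begin{theorem}\cite{NS1,NS2,SW}\label{thm:gaussian}
We have $0<\nu<\infty$. If $\xi$ is Gaussian, then the following hold.
\begin{enumerate}
\item Under Condition \ref{cond:window}, $N(f)/\la^d\to\nu\Vol(M)$ in $L^1$.
\item In the spherical model on $S^2$, for each $\eps>0$ there is $c>0$ such that for large $\ell$
$$\P\big(|N(f)/\la^2-\nu\Vol(S^2)|>\eps\big)\le e^{-cn}.$$
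\end{enumerate}
\end{theorem}

The papers cited in this subsection mostly count components of the zero set. When zero is a regular value, their number differs from $N(f)$ by $O(1)$. Further Gaussian concentration results are in \cite{Pr,RiV,Ro}. Nazarov and Sodin single out small components as the obstacle to concentration for functions which are not eigenfunctions \cite[Section 1.6.3]{NS2}.

\begin{question}\label{q}
Does the Nazarov--Sodin law hold for non-Gaussian coefficients, and in particular for random signs?
\end{question}

The closest result we know is due to Sartori. It concerns the expectation on $S^2$.

\begin{theorem}\cite[Theorem 1.1]{Sa}\label{thm:sartori}
In the spherical model on $S^2$, the expected number of components of $\{f=0\}$ is $(\nu\Vol(S^2)+o(1))\la^2$ for every $\xi$.
\end{theorem}

Its proof uses the Faber--Krahn inequality and a deterministic bound on the nodal length. The nodal volume, which is a local quantity, was shown to have universal expectation on analytic manifolds by Kabluchko, Sartori and Wigman \cite{KSW}. For the nodal count on a smooth manifold, Theorem \ref{thm:BLS} rules out a deterministic bound, and for discrete $\xi$ there is no Kac--Rice formula to replace it. A single ball of radius $1/\la$ might contain more nodal domains than the rest of $M$.

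\subsection{Our main results}
We answer Question \ref{q} under the following assumption.

\begin{condition}\label{cond:xi}
At least one of the following holds:
\begin{enumerate}
\item[(a)] $\eta\ge\la^{\eps_0}$ for some fixed $\eps_0\in(0,1]$;
\item[(b)] $\xi$ has a bounded density.
\end{enumerate}
\end{condition}

Let $N_H(f)$ be the number of nodal domains of $f$ of diffeomorphism type $H$.

\begin{theorem}[Universality]\label{thm:main}
Under Conditions \ref{cond:window} and \ref{cond:xi},
$$\frac{N(f)}{\la^d}\to\nu\Vol(M)\qquad\mbox{and}\qquad\sum_H\Big|\frac{N_H(f)}{\la^d}-\nu_H\Vol(M)\Big|\to0$$
in probability. In case (b) the convergence also holds in $L^1$.
\end{theorem}

The second limit is a non-Gaussian version, for nodal domains, of the laws for topological types found by Sarnak and Wigman \cite{SW}. We call $\xi$ \emph{subgaussian} if $\E e^{c\xi^2}<\infty$ for some $c>0$. For such coefficients the exceptional probabilities decay quickly.

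\begin{theorem}[Concentration on manifolds]\label{thm:conc}
Assume Condition \ref{cond:window}, let $\xi$ be subgaussian, and fix $\eps>0$. There is $c>0$ such that for large $\la$
$$\P\big(N(f)/\la^d<\nu\Vol(M)-\eps\big)\le e^{-cn}.$$
If Condition \ref{cond:xi} also holds, then for every fixed $A$
$$\P\big(N(f)/\la^d>\nu\Vol(M)+\eps\big)=O(\la^{-A}).$$
\end{theorem}

\begin{theorem}[Concentration on spheres]\label{thm:sphere}
In the spherical model, $N(f)/\la^d\to\nu\Vol(S^d)$ in $L^p$ for every $p<\infty$. If $\xi$ is subgaussian, then for each $\eps>0$ there is $c>0$ such that for large $\ell$
\begin{equation}\label{eqn:sphere}
\P\big(|N(f)/\la^d-\nu\Vol(S^d)|>\eps\big)\le e^{-cn}.
\end{equation}
Conversely, if the basis contains a zonal harmonic in each degree and this last conclusion holds, then $\xi$ is subgaussian.
\end{theorem}

Condition \ref{cond:xi}(a) is used only through its consequence $\max_{j\in J}\|\phi_j\|_\infty^2=O(\la^{-\eps_0}n)$. Hence Condition \ref{cond:xi} can be dropped whenever the eigenfunctions satisfy H\"ormander's sup-norm bound with a power saving. On a general manifold, for windows narrower than every power of $\la$ and $\xi$ without a bounded density, we prove only the lower bound on $N(f)$.

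\medskip
{\bf Notations.} Limits are taken as $\la\to\infty$, and $\la$ is always assumed large. The constants $c,C>0$ may change from line to line. They may depend on $M$, $\alpha$, the law of $\xi$ and parameters declared fixed, but not on $\la$ or on points of $M$. We write $B_R$ for the closed ball of radius $R$ about $0\in\R^d$, and $B(x,r)$ for a closed ball about $x$. The span of $(\phi_j)_{j\in J}$ is denoted by $V$ and carries the norm $\|\cdot\|_2$ of $L^2(dx)$. After a measurable choice of orthonormal frames we put
$$h_x(y)=h(\exp_x(y/\la)),\qquad x\in M,\ y\in\R^d.$$

\section{Supporting lemmas and proof method}
We start with the spectral facts that we need. For the first two see \cite{Ho} and \cite[Section 2]{SW}, or \cite[Chapter 8]{Sz} in the spherical model. The bounds in the third are those of H\"ormander \cite{Ho} and Sogge \cite{So}.

\begin{theorem}\label{thm:spectral}
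Under Condition \ref{cond:window}, and also in the spherical model, the following hold.
\begin{enumerate}
\item $\#\{j:\la_j\le\la\}=c_M\la^d+O(\la^{d-1})$.
\item We have $n^{-1}\sum_{j\in J}\phi_{j,x}(y)\phi_{j,x}(y')\to\E F(y)F(y')$ with all derivatives in $y,y'$, uniformly for $x\in M$ and bounded $y,y'$. Under Condition \ref{cond:window} the same is true for half-open windows.
\item For $j\in J$ we have $\|\phi_j\|_\infty\le C\la^{(d-1)/2}$ and $\|\phi_j\|_{p}^{p}\le C\la$, where $p=2(d+1)/(d-1)$.
\end{enumerate}
\end{theorem}

Fix $K$ and $R$. Part (2), combined with the Sobolev and Cauchy--Schwarz inequalities respectively, gives
\begin{equation}\label{eqn:norms}
\E\|f_x\|^2_{C^K(B_R)}\le C,\qquad\|h_x\|_{C^K(B_R)}\le C\sqrt n\|h\|_2\quad(h\in V).
\end{equation}
Interior elliptic estimates give $\|\phi_{j,x}\|_{C^K(B_R)}\le C\|\phi_{j,x}\|_{L^p(B_{R+1})}$. So by part (3),
\begin{equation}\label{eqn:sogge}
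\int_M\|\phi_{j,x}\|^p_{C^K(B_R)}dx\le C\la,
\end{equation}
and under Condition \ref{cond:xi}(a),
\begin{equation}\label{eqn:deloc}
n^{-1/2}\|\phi_{j,x}\|_{C^K(B_R)}\le C\la^{-\eps_0/2}.
\end{equation}

The next inequality says that a perturbation which is small in $L^2$ is small in $C^K$ on most wavelength balls.

\begin{lemma}[Large sieve type inequality]\label{lem:sieve}
For fixed $K,R$ and all $h\in V$,
$$\int_M\|h_x\|^2_{C^K(B_R)}dx\le C\|h\|_2^2.$$
Consequently, if $\Theta$ is $L$-Lipschitz on $C^K(B_R)$, then $h\mapsto\int_M\Theta(h_x)dx$ is $CL$-Lipschitz on $V$.
\end{lemma}
\begin{proof}
By Sobolev embedding, $\|h_x\|^2_{C^K(B_R)}\le C\sum_{i\le K+d}\la^{d-2i}\int_{B(x,(R+1)/\la)}|\nabla^ih|^2$. Integrate in $x$ and use the elliptic estimate $\|\nabla^ih\|_2\le C\|(1-\Delta)^{i/2}h\|_2\le C\la^i\|h\|_2$.
\end{proof}

\begin{lemma}[Concentration]\label{lem:conc}
Let $\Phi:V\to\R$ be $L$-Lipschitz and $0<t\le1$. For fixed $t$, the probability
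$$\P\big(|\Phi(f)-\E\Phi(f)|>5Lt\big)$$
tends to zero, uniformly in $\Phi$ and $L$. If $\xi$ is subgaussian, it is at most $3e^{-cnt^5}$ for all such $t$.
\end{lemma}
\begin{proof}
Choose $b$ with $\E\xi^21_{|\xi|>b}\le t^2$. Let $f'$ be obtained from $f$ by replacing $\xi_j$ with $\xi_j1_{|\xi_j|\le b}$. Then $|\E\Phi(f)-\E\Phi(f')|\le Lt$. Also $|\Phi(f)-\Phi(f')|\le2Lt$ outside the event
$$E=\Big\{\sum_j\xi_j^21_{|\xi_j|>b}>4nt^2\Big\}.$$
Regard $\Phi$ as a function of the coefficient vector $a\in[-b,b]^n$, and let $d_H$ be the Hamming distance. Then
$$|\Phi(a)-\Phi(a')|\le2Lb\sqrt{d_H(a,a')/n}\le Lt+\frac{Lb^2}{tn}d_H(a,a').$$
Therefore $\tilde\Phi(a)=\min_{a'\in[-b,b]^n}\big(\Phi(a')+\frac{Lb^2}{tn}d_H(a,a')\big)$ satisfies $0\le\Phi-\tilde\Phi\le Lt$. Changing one coordinate changes $\tilde\Phi$ by at most $Lb^2/tn$. Applying McDiarmid's inequality to $\tilde\Phi$ with deviation $Lt$, we bound the probability in the lemma by $2e^{-2nt^4/b^4}+\P(E)$. For fixed $t$ this tends to zero by the law of large numbers.

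If $\E e^{2c_0\xi^2}<\infty$, take $b=C\sqrt{\log(2/t)}$ with $C$ large, so that $\E\exp(c_0\xi^21_{|\xi|>b})\le e^{c_0t^2}$. This choice of $b$ is admissible by Jensen's inequality. It gives $\P(E)\le e^{-3c_0nt^2}$ and $b^4\le C/t$.
\end{proof}

A family of semialgebraic sets has \emph{bounded complexity} if its members are defined by boundedly many polynomials of bounded degree. We use the following standard facts \cite{BCR,YC}. Such sets have boundedly many connected components. Their images under polynomial maps of bounded degree have bounded complexity and no larger dimension. If such a set has dimension at most $m$, then its intersection with any ball of radius $r\ge s$ can be covered by $C(r/s)^m$ balls of radius $s$.

Part (2) of the next lemma is a Littlewood--Offord bound for semialgebraic sets; related bounds appear in \cite{FKS,GK}.

\begin{lemma}[Anti-concentration]\label{lem:LO}
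Fix $D$ and $c_1>0$. Let $v_j\in\R^D$ satisfy $c_1I\le\sum_jv_jv_j^T\le c_1^{-1}I$, and put $X=\sum_j\xi_jv_j$. Suppose that $\max_j|v_j|\le s\le1/2$.
\begin{enumerate}
\item We have $\sup_z\P(|X-z|\le s)\le Cs^D$. If $\xi$ has a bounded density, this holds for all $s>0$.
\item If $Z\subset\R^D$ has bounded complexity and dimension at most $D-q$, then $\P(\dist(X,Z)\le s)\le Cs^{q-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\xi$ is not constant, there is $\tau>0$ with $|\E e^{it\xi}|\le e^{-ct^2}$ for $|t|\le\tau$. Esseen's inequality \cite[Lemma 7.17]{TV} gives
$$\P(|X-z|\le s)\le Cs^D\int_{|\zeta|\le\tau/s}\prod_j|\E e^{i\xi\,\zeta\cdot v_j}|\,d\zeta\le Cs^D\int_{\R^D}e^{-cc_1|\zeta|^2}d\zeta.$$
If $\xi$ has a bounded density, then $X$ has density at most $C$ by \cite[Theorem 1.1]{RV}. This proves (1).

For (2), fix $b$ such that the law of $\xi$ given $|\xi|\le b$ is not a point mass. Let $p_0=\P(|\xi|\le b)$ and $J'=\{j:|\xi_j|\le b\}$. Since $\sum_j|v_j|^4\le Cs^2$, Hoeffding's inequality applied to each matrix entry shows that
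$$\sum_{j\in J'}v_jv_j^T\ge(p_0c_1/2)I$$
outside an event of probability $Ce^{-c/s^2}$. Condition on such a set $J'$ and on $(\xi_j)_{j\notin J'}$. The remaining coefficients are iid, bounded and not constant, so the proof of (1) applies to the conditional law of $X$.

By Hoeffding's inequality again, $X$ lies within $\log(1/s)$ of its conditional mean, except with probability $Ce^{-c\log^2(1/s)}\le Cs^q$. The points of this ball within distance $s$ of $Z$ can be covered by $C(s^{-1}\log(1/s))^{D-q}$ balls of radius $s$. Each of them has conditional probability at most $Cs^D$, and summing proves (2).
\end{proof}

Our argument uses the scheme of Nazarov and Sodin \cite{NS1}, which combines stability of the count under small $L^2$ perturbations with concentration of measure. Its non-Gaussian form, with a repulsion estimate, a large sieve inequality and concentration for product measures, was developed for zeros in one variable by Nguyen and Zeitouni \cite{NgZ} and by Nguyen \cite{Ng}. The unstable region is controlled in those works by the Faber--Krahn inequality or by analyticity, and neither is available on a smooth manifold. We proceed as follows.
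\begin{enumerate}
\item In Section \ref{sec:prep} we show that $f$ is locally close to $F$, and that $f$ and $\nabla f$ are rarely small together. For discrete $\xi$ this estimate still allows a large number of unstable wavelength balls.
\item Section \ref{sec:jets} contains the main new step. A ball with $\la^\delta$ critical points forces a Taylor polynomial of $f$ to lie near a variety whose codimension is as large as we wish. Lemma \ref{lem:LO} then excludes all such balls at once.
\item In Section \ref{sec:unstable} we deduce that the number of nodal domains per wavelength ball is bounded in mean square over $M$.
\item In Section \ref{sec:end} we squeeze $N(f)$ between Lipschitz functions of $f$, up to an error controlled by the previous step.
\end{enumerate}

\section{Proof of the main theorems: preparation}\label{sec:prep}
We begin with a local central limit theorem, valid in both models. The use of Sogge's bound here follows \cite{KSW}; see also \cite{Sa}.

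\begin{lemma}\label{lem:clt}
For fixed $R$ and every bounded continuous $\Theta$ on $C^2(B_R)$, we have $\E\int_M\Theta(f_x)dx\to\E\Theta(F)$.
\end{lemma}
\begin{proof}
By \eqref{eqn:sogge} and $n\ge c\la^{d-1}$,
$$\int_M\sum_{j\in J}\big(n^{-1/2}\|\phi_{j,x}\|_{C^0(B_R)}\big)^pdx\le C\la n^{-2/(d-1)}\le C/\la.$$
So $\max_jn^{-1/2}\|\phi_{j,x}\|_{C^0(B_R)}\to0$ uniformly for $x$ outside a set of measure $o(1)$. For such $x$, Lindeberg's theorem and Theorem \ref{thm:spectral}(2) show that the finite dimensional distributions of $f_x$ converge to those of $F$. Tightness in $C^2(B_R)$ follows from \eqref{eqn:norms} with $K=3$.
\end{proof}

For $u\in C^2(B_R)$, let $N^+(u)$ be the number of components of $\{y\in B_R:u(y)\ne0\}$. Let $N^-(u)$ count those which avoid $\partial B_R$, and let $N_H^-(u)$ count those which in addition have type $H$. Call $u$ \emph{regular} if zero is a regular value of both $u$ and $u|_{\partial B_R}$. The regular functions form an open set. On this set all these counts are finite and, by the isotopy lemma, locally constant.

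\begin{claim}\label{claim:gauss}
For each $R$, the field $F$ is almost surely regular on $B_R$. As $R\to\infty$,
$$\E N^\pm(F)/|B_R|\to\nu,\qquad\E N_H^-(F)/|B_R|\to\nu_H.$$
\end{claim}
\begin{proof}
The vector $(F(y),\nabla F(y))$ is nondegenerate, so regularity follows from Bulinskaya's lemma \cite[Chapter 6]{AW}. A domain contained in $B_R$ has its barycenter there. Conversely, a domain of diameter less than $r$ with barycenter in $B_{R-r}$ is counted by $N^-$. Letting $R\to\infty$ and then $r\to\infty$ gives the limits for $N^-$ and $N_H^-$. Every component meeting $\partial B_R$ contains a critical point of $F|_{\partial B_R}$. By the Kac--Rice formula \cite[Chapter 6]{AW}, the expected number of these points is $O(R^{d-1})$.
\end{proof}

We measure how unstable a function is by
$$w_K(u)=\max\Big\{1,\ \|u\|_{C^K(B_2)},\ \Big(\min_{B_1}(|u|+|\nabla u|)\Big)^{-1}\Big\}\in[1,\infty].$$
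From now on $\sigma=1/(d+2)$. It is important that the exponent below does not depend on $K$.

\begin{theorem}[Repulsion estimate]\label{thm:repulsion}
Assume Conditions \ref{cond:window} and \ref{cond:xi}, and fix $K\ge2$. For every $x\in M$,
$$\P(w_K(f_x)>T)\le C_KT^{-2\sigma}.$$
This holds for $1\le T\le\la^{\eps_0/3}$ in case (a), and for all $T\ge1$ in case (b).
\end{theorem}
\begin{proof}
We may assume that $T$ is large. By \eqref{eqn:norms}, $\P(\|f_x\|_{C^K(B_2)}>T^\sigma)\le C_KT^{-2\sigma}$. If $\|f_x\|_{C^K(B_2)}\le T^\sigma$ and $w_K(f_x)>T$, then $|f_x|+|\nabla f_x|\le C/T$ at some point of a fixed $T^{-1-\sigma}$-net of $B_1$. The covariance of $(f_x(y),\nabla f_x(y))$ converges to a nondegenerate matrix. Apply Lemma \ref{lem:LO}(1) at each net point, using \eqref{eqn:deloc} in case (a). The resulting probability is at most $CT^{d(1+\sigma)}T^{-d-1}=CT^{-2\sigma}$.
\end{proof}

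\section{Exceptional jets}\label{sec:jets}
This section is devoted to the following bound, which holds simultaneously on all wavelength balls.

\begin{theorem}\label{thm:critical}
Assume Conditions \ref{cond:window} and \ref{cond:xi}(a), and fix $A,\delta>0$. The probability that $\|f\|_2\le\la$ and some ball of radius $1/\la$ contains more than $\la^\delta$ critical points of $f$ is $O(\la^{-A})$.
\end{theorem}

Fix an integer $q>d$ and put $k=q^d$. Let $\CP_k$ be the Euclidean space of real polynomials of degree at most $k$ in $d$ variables, and let $D=\dim\CP_{k+1}$. The \emph{jet} $j_yu\in\CP_{k+1}$ is the Taylor polynomial of $z\mapsto u(y+z)$ of order $k+1$. For $P\in\CP_{k+1}$ define a linear map
$$U_P:(\CP_k)^d\to\CP_k,\qquad(p_1,\dots,p_d)\mapsto\mbox{the terms of degree at most $k$ in }\sum_ip_i\partial_iP.$$
The set of \emph{exceptional jets} is
$$W=\{P\in\CP_{k+1}:\mbox{the image of $U_P$ has codimension at least }k+1\}.$$
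It is an algebraic cone, cut out by the minors of $U_P$ of order $\dim\CP_k-k$. These minors are the multiplicity operators that Binyamini and Novikov \cite{BN} use to count zeros of holomorphic maps. The next lemma is an explicit form of Tougeron's principle that infinite multiplicity has infinite codimension \cite{To}.

\begin{lemma}\label{lem:codim}
We have $\dim W\le D-q$.
\end{lemma}
\begin{proof}
It suffices to bound the dimension of the complex cone $W_\C$ defined by the same minors. Consider the $q$-dimensional complex space of polynomials
$$P(z)=g(z_1)+\dots+g(z_d),\qquad g(t)=a_2t^2+\dots+a_{q+1}t^{q+1}.$$
If $g\ne0$, then $g'$ vanishes at zero to some order $b\le q$. Let $\mathfrak m=(z_1,\dots,z_d)$. The image of $U_P$ is the ideal of $\C[z]/\mathfrak m^{k+1}$ generated by the $g'(z_i)$, or equivalently by the $z_i^b$. Its codimension is at most $b^d\le k$, so $P\notin W_\C$. Thus $W_\C$ meets a linear space of dimension $q$ only at the origin, and the projective dimension theorem gives the claim.
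\end{proof}

We next show that a cluster of critical points produces a nearly exceptional jet, however close together the points are. The tool is Kergin interpolation, which was applied to zeros and critical points of Gaussian fields in \cite{AL,GS}.

\begin{lemma}\label{lem:cluster}
There are $C$ and $\theta\in(0,1]$, depending only on $k,d$, with the following property. If $0<r\le1$ and a smooth function $u$ has $k+1$ distinct critical points in $B(y,r)\subset\R^d$, then
$$\dist(j_yu,W)\le Cr^\theta\|u\|_{C^{k+2}(B(y,r))}.$$
\end{lemma}
\begin{proof}
As $W$ is a cone, we may assume that the norm on the right is one, and that $y=0$. Let $z_0,\dots,z_k$ be the critical points and put $P=j_0u$. The Kergin interpolant of a function $h$ is
$$\Pi h(z)=\sum_{a=0}^k\int_{\Sigma_a}\nabla^ah(s_0z_0+\dots+s_az_a)(z-z_0,\dots,z-z_{a-1})\,ds,$$
where $\Sigma_a$ is the standard $a$-simplex, of mass $1/a!$. It belongs to $\CP_k$ and agrees with $h$ at $z_0,\dots,z_k$ \cite{MM}. The formula shows that $\|\Pi h\|\le C\|h\|_{C^k(B_r)}$.

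Let $\mathbf p=(p_1,\dots,p_d)\in(\CP_k)^d$ have norm at most one, and put $h=\sum_ip_i\partial_iu$. Then $h$ vanishes at every $z_a$, and its Taylor polynomial of order $k$ at zero is $U_P\mathbf p$. Hence $\|U_P\mathbf p-h\|_{C^k(B_r)}\le Cr$. For any linear combination $\mu$ of the evaluations at $z_0,\dots,z_k$, we get
$$|\mu(U_P\mathbf p)|=|\mu(U_P\mathbf p-h)|=|\mu(\Pi(U_P\mathbf p-h))|\le Cr\|\mu\|_{\CP_k^*}.$$
These functionals form a subspace of $\CP_k^*$ of dimension $k+1$. So $k+1$ of the $\dim\CP_k$ singular values of $U_P$ are $O(r)$, and the others are $O(1)$. It follows that every minor defining $W$ is $O(r)$ at $P$. We finish by applying \L ojasiewicz's inequality \cite[Section 2.6]{BCR} to the sum of squares of these minors, on a fixed ball of $\CP_{k+1}$.
\end{proof}

\begin{lemma}\label{lem:count}
Fix $K\ge k+2$, and let $\Lambda\ge2$. Suppose that $u$ is smooth, $\|u\|_{C^K(B_2)}\le\Lambda$, and $\dist(j_yu,W)\ge1/\Lambda$ for all $y\in B_1$. Then $u$ has at most $C_K\Lambda^{C_0/(K-1)}$ critical points in $B_1$, where $C_0$ depends only on $k,d$.
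\end{lemma}
\begin{proof}
Put $r=c\Lambda^{-2/\theta}$. For small enough $c$ and $c'$, Lemma \ref{lem:cluster} yields the following.
\begin{itemize}
\item[$(*)$] If $\|\tilde u-u\|_{C^{k+2}(B_2)}\le c'/\Lambda$ and $y\in B_1$, then $\tilde u$ has at most $k$ critical points in $B(y,r)$.
\end{itemize}
Indeed, $\dist(j_y\tilde u,W)\ge1/(2\Lambda)$, while $\|\tilde u\|_{C^{k+2}(B_2)}\le2\Lambda$.

Let $\tau=c''r^{k+1}/\Lambda$ and $r_0=c_K(\tau/\Lambda)^{1/(K-1)}$, with $c''$ and $c_K$ small. Cover $B_1$ by $O(r_0^{-d})$ balls $B'$ of radius $r_0$ centered in $B_1$. On each of them the Taylor polynomial $Q$ of $u$ of order $K-1$ satisfies $|\nabla u-\nabla Q|\le\tau$. The semialgebraic set
$$Y=\{y\in B'\cap B_1:|\nabla Q(y)|\le\tau\}$$
contains all critical points of $u$ in $B'\cap B_1$, and it has at most $C_K$ components. Moreover $|\nabla u|\le2\tau$ on $Y$.

We claim that the component of a point $y_0\in Y$ lies in $B(y_0,r)$. If not, by connectedness it contains points $y_1,\dots,y_k$ with $|y_a-y_0|=ar/k$. The points $y_0,\dots,y_k$ are $r/k$-separated. Let $\psi$ be a fixed smooth function supported in $B_{1/2}$ and equal to one near zero, and set
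$$\tilde u(y)=u(y)-\sum_{a=0}^k\psi\big(k(y-y_a)/r\big)\,\nabla u(y_a)\cdot(y-y_a).$$
Every $y_a$ is a critical point of $\tilde u$, and $\|\tilde u-u\|_{C^{k+2}}\le C\tau r^{-k-1}\le c'/\Lambda$. This contradicts $(*)$.

By $(*)$ applied to $u$ itself, each component of $Y$ therefore contains at most $k$ critical points. Their total number in $B_1$ is at most $C_Kr_0^{-d}$, which has the required form.
\end{proof}

It remains to keep the jets of $f$ away from $W$. We cannot apply Lemma \ref{lem:LO} to them directly. When $\alpha=1$ the limit field solves $\Delta F+F=0$, so the covariance of the jet degenerates. To remove the degeneracy we use the operator
$$G=\frac{\Delta+\la^2}{2\la\eta},\qquad G\phi_j=t_j\phi_j,\qquad t_j=\frac{\la^2-\la_j^2}{2\la\eta}\in[0,1]\quad(j\in J),$$
and replace the jet by the vector
$$\CJ_{x,y}h=\big(\partial^\beta(G^ah)_x(y)\big)_{\beta_d\le1,\ a\ge0,\ |\beta|+2a\le k+1}.$$
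The map $(\beta,a)\mapsto\beta+2ae_d$ is a bijection onto the multi-indices of length at most $k+1$. So $\CJ_{x,y}h\in\R^D$.

\begin{claim}\label{claim:cov}
The covariance of $\CJ_{x,y}f$ converges to a positive definite matrix, uniformly for $x\in M$ and $y\in B_1$.
\end{claim}
\begin{proof}
Suppose that $\alpha<1$. In the variable $y$, the coefficients of $G$ converge with all derivatives to those of $(\Delta_{\R^d}+1)/(2-2\alpha)$. By Theorem \ref{thm:spectral}(2), the covariance converges to the Gram matrix in $L^2(\rho_\alpha)$ of the polynomials $(i\zeta)^\beta((1-|\zeta|^2)/(2-2\alpha))^a$. Their leading terms in $\zeta_d$ show that they are linearly independent, and the support of $\rho_\alpha$ has nonempty interior.

Suppose that $\alpha=1$. The entries of the covariance are
$$\frac1n\sum_{j\in J}t_j^{a+a'}\partial^\beta\phi_{j,x}(y)\,\partial^{\beta'}\phi_{j,x}(y),$$
and $t_j=(\la-\la_j)/\eta+o(1)$. Cut the window into a fixed number $m$ of equal pieces. Each piece is a monochromatic window of diverging width, and it contains $(1/m+o(1))n$ indices. Replacing $t_j$ by a constant on each piece costs $O(1/m)+o(1)$, by Cauchy--Schwarz. Apply Theorem \ref{thm:spectral}(2) to each piece and then let $m\to\infty$. The entries converge to
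$$\int_0^1t^{a+a'}dt\cdot\E\,\partial^\beta F(0)\partial^{\beta'}F(0).$$
This is a principal submatrix of the tensor product of two Gram matrices. The first is positive definite because the powers of $t$ are independent. So is the second, because a nonzero polynomial of degree at most one in $\zeta_d$ cannot vanish on the unit sphere.
\end{proof}

\begin{proof}(of Theorem \ref{thm:critical})
Choose $q$ so large that $\eps_0(q-d-1)/2\ge A+d(d+3)$, and fix $x\in M$. We work on the event $\|f\|_2\le\la$. Since $G$ is a contraction of $V$, \eqref{eqn:norms} gives
\begin{equation}\label{eqn:crude}
\|(G^af)_x\|_{C^K(B_2)}\le C_K\la^{d+1}\qquad\mbox{for all $a\ge0$ and fixed $K$.}
\end{equation}

Each entry of $\CJ_{x,y}$ is a differential operator of order at most $k+1$. Thus $\CJ_{x,y}h=\mathbf A(y)\,j_yh_x$ for a linear map $\mathbf A(y):\CP_{k+1}\to\R^D$. In the variable $y$, the coefficients of $\la^{-2}\Delta$ are functions of $y/\la$ with bounded derivatives of every order. Also $\la/\eta\le\la$. Hence the derivatives of $\mathbf A$ of order $m\ge0$ are $O(\la^{k+1-m})$ on $B_1$. In particular, the Taylor polynomial $\tilde{\mathbf A}$ of $\mathbf A$ of order $k+d+2$ satisfies $\|\mathbf A-\tilde{\mathbf A}\|\le C\la^{-d-2}$ on $B_1$. The deterministic set
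$$Z=\{\tilde{\mathbf A}(y)P:y\in\R^d,\ P\in W\}$$
has bounded complexity. By Lemma \ref{lem:codim}, its dimension is at most $D-(q-d)$.

Suppose that
\begin{equation}\label{eqn:bad}
\|j_yf_x-P\|\le\la^{-k-2}\qquad\mbox{for some $y\in B_1$ and $P\in W$.}
\end{equation}
Then $\|P\|\le C\la^{d+1}$ by \eqref{eqn:crude}, and so
$$|\CJ_{x,y}f-\tilde{\mathbf A}(y)P|\le\|\mathbf A(y)\|\la^{-k-2}+\|\mathbf A(y)-\tilde{\mathbf A}(y)\|\,\|P\|\le C/\la.$$
Let $y'$ be the point nearest to $y$ in a fixed $\la^{-d-2}$-net of $B_1$. Using \eqref{eqn:crude} again, we get $\dist(\CJ_{x,y'}f,Z)\le C/\la$.

Now $\CJ_{x,y'}f=\sum_j\xi_jv_j$ with $v_j=n^{-1/2}(t_j^a\partial^\beta\phi_{j,x}(y'))_{\beta,a}$. By \eqref{eqn:deloc} and Claim \ref{claim:cov}, Lemma \ref{lem:LO}(2) applies with $s=C\la^{-\eps_0/2}$. We sum over the $O(\la^{d(d+2)})$ net points $y'$, and over the $O(\la^d)$ points $x$ of a maximal $1/\la$-separated subset of $M$. The probability that $\|f\|_2\le\la$ and \eqref{eqn:bad} holds for one of these $x$ is at most
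$$C\la^{d(d+3)}\la^{-\eps_0(q-d-1)/2}\le C\la^{-A}.$$

Outside this event, Lemma \ref{lem:count} applies to all these $f_x$ with $\Lambda=\la^{k+d+2}$ and any fixed $K\ge k+2$. For large $K$ it gives at most $\la^{\delta/2}$ critical points in each $B(x,1/\la)$. Every ball of radius $1/\la$ is covered by $O(1)$ of these balls.
\end{proof}

\section{Nodal domains over unstable balls}\label{sec:unstable}
In each nodal domain of $f$ choose one point where $|f|$ is maximal, and call it the \emph{anchor} of the domain. Anchors are critical points. Let $m_R(x)$ be the number of anchors in $B(x,R/\la)$, and put
$$S(f)=\int_Mm_1(x)^2dx.$$
Our estimates come from measurable majorants that do not depend on the choice of anchors.

\begin{proposition}\label{prop:S}
Assume Conditions \ref{cond:window} and \ref{cond:xi}. Then
$$\lim_{S_0\to\infty}\limsup_{\la\to\infty}\P(S(f)>S_0)=0.$$
If $\xi$ is subgaussian, there is a constant $S_0$ such that $\P(S(f)>S_0)=O(\la^{-A})$ for every fixed $A$. In case (b) we also have $\E S(f)\le C$.
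\end{proposition}

For moderately unstable balls we use polynomial approximation, in the manner of Yomdin \cite{Yo} and of \cite{BP}.

\begin{lemma}\label{lem:coarse}
For fixed $K\ge2$ we have $m_1(x)\le C_Kw_K(f_x)^{2d/K}$.
\end{lemma}
\begin{proof}
Let $w=w_K(f_x)$, which we may assume finite. The gradient vanishes at an anchor, so $|f_x|\ge1/w$ at each anchor in $B_1$. Cover $B_1$ by $O(r^{-d})$ balls $B'\subset B_2$ of radius $r=c_Kw^{-2/K}$. On each $B'$ the Taylor polynomial $Q$ of order $K-1$ satisfies $|f_x-Q|\le1/(3w)$. The set $\{y\in B':|Q(y)|>1/(2w)\}$ contains all anchors in $B'\cap B_1$, and it has at most $C_K$ components. Since $f_x$ has no zero on this set, each component lies in one nodal domain and contains at most one anchor.
\end{proof}

\begin{proof}(of Proposition \ref{prop:S})
Take $K=4d(d+2)$, so that $m_1(x)^2\le Cw_K(f_x)^\sigma$. In case (b), Theorem \ref{thm:repulsion} immediately gives $\E S(f)\le C$.

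Put $\gamma=\eps_0/20$ in case (a) and $\gamma=1/20$ in case (b). Let $E$ be the event that $m_1(x)^2\le\la^{\gamma\sigma}$ for all $x$. We claim that for every fixed $A$,
\begin{equation}\label{eqn:E}
\P(E^c)\le\P(\|f\|_2>\la)+O(\la^{-A}).
\end{equation}
In case (a) this is Theorem \ref{thm:critical}. In case (b), apply Theorem \ref{thm:repulsion} with $T=\la^{(A+d)/(2\sigma)}$ and a larger exponent $K'$, at each point of a maximal $1/\la$-separated set. Outside an event of probability $O(\la^{-A})$, Lemma \ref{lem:coarse} then gives $m_1\le CT^{2d/K'}$ everywhere, and it suffices to take $K'$ large. Note that $\P(\|f\|_2>\la)\le\la^{-2}$ always. For subgaussian $\xi$ this probability is at most $n\P(|\xi|>\la)=O(\la^{-A})$.

On $E$ we have $S(f)\le C\Psi(f)$, where
$$\Psi(h)=\int_M\min\{w_K(h_x),\la^\gamma\}^\sigma dx.$$
By Theorem \ref{thm:repulsion}, $\E\Psi(f)\le C$. Together with \eqref{eqn:E} and Markov's inequality, this proves the first assertion.

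The function $t\mapsto\min\{1/t,\la^\gamma\}$ is $\la^{2\gamma}$-Lipschitz on $[0,\infty)$, and $t\mapsto t^\sigma$ is $1$-Lipschitz on $[1,\infty)$. So Lemma \ref{lem:sieve} shows that $\Psi$ is $C\la^{2\gamma}$-Lipschitz on $V$. For subgaussian $\xi$, Lemma \ref{lem:conc} with $t=\la^{-2\gamma}$ gives
$$\P\big(\Psi(f)>\E\Psi(f)+5C\big)\le3\exp(-cn\la^{-10\gamma})\le3\exp(-c\sqrt\la).$$
Combined with \eqref{eqn:E}, this proves the second assertion.
\end{proof}

For a single eigenfunction the bound is deterministic. It follows from a known local form of the Faber--Krahn inequality (compare \cite{GM}), whose short proof we include.

\begin{lemma}\label{lem:FK}
In the spherical model, $m_R(x)\le CR^d$ for all $x$ and all $R\ge1$, for every choice of coefficients. In particular $S(f)\le C$ and $N(f)\le C\la^d$.
\end{lemma}
\begin{proof}
Let $\Omega$ be a nodal domain with anchor $z$, and let $v=|f|1_\Omega$, a Lipschitz function. Suppose that $\psi$ is smooth and convex, vanishes near zero, and satisfies $0\le\psi'\le1$. Then $\psi(v)$ is smooth and $\Delta\psi(v)\ge-\la^2v$. Letting $\psi(t)\to t$ on $[0,\infty)$ shows that $\Delta v+\la^2v\ge0$ weakly. The local maximum estimate for subsolutions \cite[Theorem 8.17]{GT} gives
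$$v(z)^2\le C\la^d\int_{B(z,1/\la)}v^2\le C\la^dv(z)^2\Vol(\Omega\cap B(z,1/\la)).$$
So the domains anchored in $B(x,R/\la)$ occupy disjoint parts of $B(x,(R+1)/\la)$, each of volume at least $c\la^{-d}$.
\end{proof}

\section{Proof of the main theorems: completion}\label{sec:end}
Write $\bar N=N(f)/(\la^d\Vol(M))$. We use a version of the integral-geometric sandwich of \cite{NS2}. For fixed $R\ge1$, Fubini's theorem gives
\begin{equation}\label{eqn:fubini}
\int_Mm_R(x)dx=(1+o(1))|B_R|\,\bar N,
\end{equation}
where the $o(1)$ is uniform in $f$. Moreover
\begin{equation}\label{eqn:sandwich}
N^-(f_x)\le m_R(x)\le N^+(f_x).
\end{equation}
Indeed, a component avoiding $\partial B_R$ is an entire nodal domain, and distinct anchors lie in distinct components.

We now make the local counts Lipschitz. For $b\ge1$, let $\mathcal O_b\subset C^2(B_R)$ be the open set of regular functions with $N^+\le b$, and put
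$$\chi(u)=\min\{1,\ b\,\dist(u,\mathcal O_b^c)\}.$$
Define $\chi N^\pm$ to be zero outside $\mathcal O_b$. These functions are bounded by $b$ and are $b^2$-Lipschitz. To see this, consider the segment joining $u$ and $u'$. If it stays in $\mathcal O_b$, then $N^\pm$ is constant along it. If it leaves $\mathcal O_b$, then $\chi(u)+\chi(u')\le b\|u-u'\|_{C^2}$. By Lemma \ref{lem:sieve}, the functionals
$$\Phi^\pm(h)=\frac1{|B_R|}\int_M(\chi N^\pm)(h_x)dx,\qquad\Phi^0(h)=\int_M(1-\chi(h_x))dx$$
are Lipschitz on $V$, with constants independent of $\la$.

As $b\to\infty$, the function $\chi$ increases to the indicator of the set of regular functions. Given $\eps>0$, Claim \ref{claim:gauss} and Lemma \ref{lem:clt} therefore allow the following choices. First fix $R$ large in terms of $\eps$. Then, for any $\eps'>0$, fix $b$ large in terms of $\eps,\eps',R$. For large $\la$ we obtain
\begin{equation}\label{eqn:means}
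\E\Phi^-(f)\ge\nu-\eps,\qquad\E\Phi^+(f)\le\nu+\eps,\qquad\E\Phi^0(f)\le\eps'.
\end{equation}
Let $E_0$ be the event that $\Phi^-(f)$ and $\Phi^+(f)$ are within $\eps$ of their means and $\Phi^0(f)\le2\eps'$. By Lemma \ref{lem:conc}, $\P(E_0^c)\to0$. If $\xi$ is subgaussian, then $\P(E_0^c)\le e^{-cn}$. All of this holds in both models and does not use Condition \ref{cond:xi}.

\subsection{The lower tail}
On $E_0$, equations \eqref{eqn:fubini}--\eqref{eqn:means} give $(1+o(1))\bar N\ge\Phi^-(f)\ge\nu-2\eps$. Hence
\begin{equation}\label{eqn:lower}
\P(\bar N<\nu-3\eps)\le\P(E_0^c).
\end{equation}
The same argument applies to $\chi N_H^-$ and the anchors of domains of type $H$. Writing $\bar N_H=N_H(f)/(\la^d\Vol(M))$, we get for each $H$
\begin{equation}\label{eqn:lowerH}
(\nu_H-\bar N_H)_+\to0\qquad\mbox{in probability.}
\end{equation}

\subsection{The upper tail}
An anchor in $B(x,R/\la)$ is counted by $m_1(x')$ for all $x'$ in a ball of radius $1/\la$. Thus $m_R(x)\le C\la^d\int_{B(x,(R+1)/\la)}m_1$, and consequently $\int_Mm_R^2\le C_RS(f)$. Split $m_R(x)$ as $\chi(f_x)m_R(x)+(1-\chi(f_x))m_R(x)$. By \eqref{eqn:fubini}, \eqref{eqn:sandwich} and Cauchy--Schwarz, whenever $S(f)<\infty$ we have
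$$(1+o(1))\bar N\le\Phi^+(f)+C_R\big(\Phi^0(f)S(f)\big)^{1/2}.$$
Given $S_0$, choose $\eps'$ so that $C_R(2\eps'S_0)^{1/2}\le\eps$. Then for large $\la$,
\begin{equation}\label{eqn:upper}
\P(\bar N>\nu+4\eps)\le\P(E_0^c)+\P(S(f)>S_0).
\end{equation}

\begin{proof}(of Theorems \ref{thm:main} and \ref{thm:conc})
Combining \eqref{eqn:lower} and \eqref{eqn:upper} with Proposition \ref{prop:S} gives Theorem \ref{thm:conc}. It also gives $\bar N\to\nu$ in probability under the assumptions of Theorem \ref{thm:main}. For the topological types, we have
$$\sum_H|\bar N_H-\nu_H|=\bar N-\nu+2\sum_H(\nu_H-\bar N_H)_+.$$
The last sum tends to zero in $L^1$ by \eqref{eqn:lowerH} and dominated convergence, since $\sum_H\nu_H<\infty$. Finally, \eqref{eqn:fubini} with $R=1$ gives $\bar N^2\le CS(f)$. So in case (b) the variables $\bar N$ are bounded in $L^2$, and the convergence holds in $L^1$.
\end{proof}

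\subsection{Spherical harmonics}
The converse in Theorem \ref{thm:sphere} rests on the fact that functions near a zonal harmonic have few nodal domains. The same fact underlies the sharpness example in \cite{NS1}.

\begin{proof}(of Theorem \ref{thm:sphere})
By Lemma \ref{lem:FK}, the last term in \eqref{eqn:upper} vanishes for large $S_0$, and $\bar N\le C$. So \eqref{eqn:lower} and \eqref{eqn:upper} give the convergence in $L^p$, and they give \eqref{eqn:sphere} for subgaussian $\xi$.

For the converse, let $\phi_1$ be the zonal element of the basis. We first show that there is $\tau>0$ such that for large $\ell$,
\begin{equation}\label{eqn:zonal}
N(\phi_1+h)\le\tfrac12\nu\Vol(S^d)\la^d\qquad\mbox{whenever $h\in V$ and }\|h\|_2\le\tau.
\end{equation}
Fix $R$, and fix two caps about the poles of total measure $\kappa$. By Darboux's formula \cite[Theorem 8.21.8]{Sz} and interior elliptic estimates, uniformly for $x$ outside the caps,
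$$\phi_{1,x}(y)=a_x\cos(e_x\cdot y+\vartheta_x)+o(1)\qquad\mbox{in }C^1(B_R),$$
where $|e_x|=1$ and $a_x\ge c_d>0$. Suppose that $|h_x|+|\nabla h_x|\le c_d/20$ on $B_R$. At an anchor of $\phi_1+h$ the gradient vanishes, so $|\sin(e_x\cdot y+\vartheta_x)|\le1/10$. The anchors therefore lie in the $O(R)$ slabs of $B_R$ where $|\cos(e_x\cdot y+\vartheta_x)|>1/2$. Each slab is convex and contains no zero of $(\phi_1+h)_x$, so it contains at most one anchor. Thus $m_R(x)\le CR$.

By Lemma \ref{lem:sieve}, the remaining points $x$ have measure at most $\kappa+C_R\tau^2$. For them $m_R(x)\le CR^d$ by Lemma \ref{lem:FK}. So \eqref{eqn:fubini} gives
$$N(\phi_1+h)/\la^d\le C\big(R^{1-d}+\kappa+C_R\tau^2\big).$$
Choosing $R$ large, and then $\kappa$ and $\tau$ small, proves \eqref{eqn:zonal}.

The event $\sum_{j\ne1}\xi_j^2\le2n$ has probability at least $1/2$ and is independent of $\xi_1$. If it occurs and $|\xi_1|\ge\sqrt{2n}/\tau$, then $f$ is a nonzero multiple of some $\phi_1+h$ with $\|h\|_2\le\tau$. Hence \eqref{eqn:sphere} and \eqref{eqn:zonal} imply
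$$\P\big(|\xi|\ge\sqrt{2n}/\tau\big)\le2e^{-cn}$$
for all large $\ell$. The ratio of consecutive values of $n$ tends to one, so $\P(|\xi|\ge t)\le2e^{-c't^2}$ for all large $t$. Thus $\xi$ is subgaussian.
\end{proof}

\end{document}
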